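\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Hyperbolicity for arbitrary fibers]{On Viehweg hyperbolicity and Campana isotriviality for smooth families with arbitrary fibers}
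\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For smooth families of quasi-projective manifolds, we consider the problem of extending the hyperbolicity conjecture of Viehweg and the isotriviality conjecture of Campana to arbitrary fibers. Such fibers can vary even over the projective line, so we measure the variation by the graded ring of pluri-forms coming from Campana's core of the fiber.

Our main theorem says that this ring \emph{depends only on the core of the base}. This gives both statements with no assumption on the fibers. In an appendix we deduce that the dimension of the core is subadditive in smooth families, and show that it is not additive.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{smooth family} we mean a morphism $U\to V$ of complex quasi-projective manifolds, obtained from a smooth projective family by removing a relative simple normal crossing (snc) divisor, possibly empty. A principle going back to Shafarevich says that $V$ is hyperbolic to the extent that the fibers vary. For canonically polarized fibers, three conjectures made this precise. Viehweg predicted that maximal variation forces $V$ to be of log general type. Kebekus and Kov\'acs \cite{KK} proposed to bound the variation by the log Kodaira dimension $\bar\kappa(V)$, when it is nonnegative. Campana \cite{Cam11} predicted isotriviality whenever $V$ is \emph{special}.

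Following the work of Viehweg and Zuo \cite{VZ1,VZ2}, these are now theorems \cite{CP,Taj16}. They were extended to projective fibers with good minimal models in \cite{PS,Taj23}. For pairs, there are results in the log general type case under klt or ampleness assumptions \cite{WW1,WW2}, and in the klt Calabi-Yau case \cite{Deng}. All of them start from pluricanonical forms on the fibers. So even granting the abundance conjecture, whose proof was recently announced (cf.\ \cite{Xu}), they leave open what happens for uniruled fibers and for general non-compact fibers.

The conjectures cannot be extended literally. Indeed, blow up $\PP^2$ at four fixed general points and at a fifth point moving on a general line. This gives a non-isotrivial smooth family over $\PP^1$. On the other hand, every quasi-projective manifold $F$ has a canonical part of general type, its \emph{core} $F\dashrightarrow C(F)$ \cite{Cam04,Cam11}. We write $\ess(F)=\dim C(F)$. The pluricanonical forms on $C(F)$ whose pullbacks are regular on $F$ and logarithmic at infinity form a graded algebra $R(F)$, which we call the \emph{core ring} (Definition \ref{core.ring}). It determines $C(F)$ birationally. If $F$ is of log general type, it is the log canonical ring. Our aim is to show that, for this invariant, all three statements hold for all smooth families.

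\begin{Thm}[Hyperbolicity - see Theorem \ref{main} and Corollary \ref{three} for details]
In any smooth family $U\to V$, the core ring of the geometric generic fiber is defined over the algebraic closure of the function field of $C(V)$. In particular, the very general fibers have isomorphic core rings if $V$ is special, and $V$ is of log general type if the core rings have maximal variation.
\end{Thm}

The difficulty is that the cores of the fibers are given only as images of rational maps. We have no smooth family of cores to which the known theorems could be applied, and pencils of hypersurfaces show that singular families are not hyperbolic. We take the positivity from the moduli of stable pairs, and bound the resulting Higgs field by the Kodaira-Spencer forms of the \emph{original} family (Proposition \ref{estimate}). From the minimal model program we need only \cite{BCHM} and the moduli theory of stable pairs. In particular we use neither abundance nor finite generation of $R(F)$. We claim nothing about the birational type of the fibers beyond their cores.

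As an application, we prove
\[
\ess(U)\le \ess(F)+\ess(V)
\]
for a very general fiber $F$. This is a counterpart for the core of the upper bound on Kodaira dimensions conjectured by Popa \cite{Popa}. The inequality can be strict.

In \S\ref{prep.sec} we recall the core and describe its ring by a klt pair. In \S\ref{main.sec} we state and prove the main theorem. The appendix contains the application. We work over $\C$, except that the algebraic constructions of \S\ref{prep.sec} are also applied over function fields.

\section{Preparation - Setup and core rings}\label{prep.sec}

A \emph{log pair} $(X,E)$ is a smooth projective variety with a reduced snc divisor. A \emph{log tensor} is a section of some $\Sym^m\Omega^p_X(\log E)$. It has at most a logarithmic pole along every prime divisor on every smooth birational model of $X$. The log tensors depend only on $U=X\setminus E$, and are unchanged by smooth proper birational modifications of $U$. A \emph{fibration} is a dominant rational map with geometrically integral generic fiber.

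For a nonzero rational $m$-canonical form $\sigma$ on a variety $W$, and a prime divisor $P$ on a smooth model of $W$, we put
\[
a_P(\sigma):=1+\frac{1}{m}\ord_P(\sigma).
\]
If $\sigma\in H^0(W,m(K_W+\Delta))$ for a pair $(W,\Delta)$ on which $P$ has a center, then $a_P(\sigma)$ is at least the log discrepancy of $P$.

Let $g\colon X\dashrightarrow W$ be dominant, with $X$ smooth, and let $G\subset X$ be a prime divisor. If $G$ dominates $W$, pullbacks of rational tensors have no pole along $G$. Otherwise, by Zariski's lemma on divisorial valuations, $\ord_G$ restricts to $e\cdot\ord_P$ for a prime divisor $P$ on a smooth model of $W$. We then say that \emph{$G$ lies over $P$ with multiplicity $e$}.

\begin{Lem}\label{order}
Suppose that $G$ lies over $P$ with multiplicity $e$, and let $\sigma\ne0$ be a rational section of $\Sym^m\Omega^r_W$.
\begin{enumerate}
\item The tensor $g^*\sigma$ has at most a logarithmic pole along $G$ if and only if $\sigma$ has at most a logarithmic pole along $P$. If $e=1$, the same holds for having no pole.
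\item If $r=\dim W$, then $g^*\sigma$ has at most a logarithmic pole (resp., no pole) along $G$ if and only if $a_P(\sigma)\ge0$ (resp., $e\,a_P(\sigma)\ge1$).
\end{enumerate}
\end{Lem}

\begin{proof}
At a general point of $G$ there are coordinates in which $G=(x_1=0)$ and $g=(x_1^e,x_2,\dots,x_{\dim W})$. Both assertions can be read off from this.
\end{proof}

\begin{Def}[{cf.\ \cite{Cam04,Cam11}}]
Let $(X,E)$ be a log pair and let $g\colon X\dashrightarrow W$ be dominant, with $p=\dim W\ge0$. Let $L_g$ be the saturation of $g^*K_W$ in $\Omega_X^p(\log E)$, which is a line bundle. We call $g$ \emph{of general type} if $\kappa(L_g)\ge p$. We call $U=X\setminus E$ \emph{special} if there is no such map with $p>0$.
\end{Def}

Passing to the Stein factorization does not change $L_g$. The next two lemmas are standard in Campana's theory. We prove them in the form we use. The first one holds over any field of characteristic $0$.

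\begin{Lem}[Orbifold base]\label{orb.base}
Let $(X,E)$ be a log pair and $g\colon X\dashrightarrow W$ a fibration. There are a smooth projective model $\widetilde W$ of $W$ and a $\Q$-divisor $B=\sum b_PP$ on it, with snc support and $0\le b_P\le 1$, such that:
\begin{enumerate}
\item $H^0(X,L_g^{\otimes m})=g^*H^0(\widetilde W,\lfloor m(K_{\widetilde W}+B)\rfloor)$ for all $m\ge0$;
\item\label{mult} if $b_P<1$, then some prime divisor $G\not\subset E$ of $X$ lies over $P$ with multiplicity $1/(1-b_P)$.
\end{enumerate}
\end{Lem}

\begin{proof}
On a given projective model of $W$, only finitely many prime divisors of $X$ have image of codimension at least $2$. So we can choose $\widetilde W$ such that every prime divisor of $X$ either dominates $\widetilde W$ or lies over a divisor on $\widetilde W$. Let $b_P$ be the minimum of $1-1/e$ over all $G\not\subset E$ lying over $P$, where $e$ is the multiplicity. Put $b_P=1$ if there is no such $G$. By generic smoothness, $b_P=0$ for all but finitely many $P$. After a further log resolution, whose exceptional divisors get the coefficient $1$, the support of $B$ is snc.

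On a log resolution of $g$, the saturation of $g^*K_W$ is trivial on the generic fiber. Hence every section of $L_g^{\otimes m}$ is of the form $g^*\sigma$. By Lemma \ref{order}, $g^*\sigma$ is a log tensor if and only if $a_P(\sigma)\ge1-b_P$ for all $P\subset\widetilde W$. For the necessity when $b_P=1$, we use a divisor over $P$ on a higher model of $X$.
\end{proof}

Thus a fibration $g$ is of general type if and only if $K_{\widetilde W}+B$ is big. In that case the ratios of sections of powers of $L_g$ generate $\C(W)$.

\begin{Lem}[Restriction]\label{restriction}
Let $X\to Z$ be a smooth projective morphism with connected fibers onto a smooth variety, and let $E$ be a relative snc divisor. Let $g\colon X\dashrightarrow W$ be dominant, with $r=\dim W$. Suppose that there are rational $m$-canonical forms $\sigma_i$ on $W$, whose ratios generate $\C(W)$, such that the $g^*\sigma_i$ are sections of $\Sym^m\Omega^r_X(\log E)$. Then for general $z\in Z$, the map $g|_{X_z}$ onto its image is of general type for $(X_z,E_z)$.
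\end{Lem}

\begin{proof}
Let $j$ be the rank of $g|_{X_z}$, and let $L\subset\Omega^r_X(\log E)$ be the saturation of $g^*K_W$. The bundle $\Omega^r_X(\log E)|_{X_z}$ is filtered with graded pieces $\Lambda^{r-i}T_z^*Z\otimes\Omega^i_{X_z}(\log E_z)$. At a general point of $X_z$, the line $L$ is spanned by a product of $r$ one-forms from $W$. We can take $r-j$ of them conormal to $X_z$ and the other $j$ independent on $X_z$. So $L|_{X_z}$ maps nontrivially to the piece with $i=j$. A suitable linear form on the first factor gives a nonzero map $L|_{X_z}\to L_{g|_{X_z}}$. The sections $g^*\sigma_i$ show that $\kappa(L|_{X_z})\ge j$.
\end{proof}

\begin{Thm}[{The core, \cite{Cam04}, \cite{Cam11}}]\label{core}
Every log pair $(X,E)$ has a fibration $c\colon X\dashrightarrow C(U)$ of general type whose very general fiber is special. Here the fibers are taken on a log resolution of $c$, with the preimage of $E$ as boundary. Moreover, $U=X\setminus E$ is special if $\bar\kappa(U)=0$.
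\end{Thm}

By Lemma \ref{restriction}, every map of general type is constant on the very general fiber of $c$, and so factors through $c$. In particular, the subfield $\C(C(U))\subset\C(U)$ is unique.

\begin{Def}\label{core.ring}
We put $\ess(U):=\dim C(U)$, and call $R(U):=\bigoplus_{m\ge0}H^0(X,L_c^{\otimes m})$ the \emph{core ring} of $U$.
\end{Def}

Let $K$ be the function field of a complex variety. Since $\Kb$ is abstractly isomorphic to $\C$, the above applies to log pairs over $\Kb$. If the pair is defined over $K$, then so is its core, by uniqueness and Galois descent.

The pair in Lemma \ref{orb.base} is only log canonical. The following proposition lets us work with a klt pair without losing the ring.

\begin{Prop}\label{klt.model}
Let $(X,E)$ be a geometrically integral log pair over a field of characteristic $0$, and let $g$ be a fibration of general type with positive dimensional base. Then the base has a projective model $W$, carrying a klt pair $(W,\Delta)$ with $K_W+\Delta$ ample, such that:
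\begin{enumerate}
\item\label{ring} for some rational $\lambda>1$ and all $m\ge0$,
\[
H^0(X,L_g^{\otimes m})=g^*H^0(W,\lfloor m(K_W+\lambda\Delta)\rfloor);
\]
\item\label{reduced} over every prime divisor of $W$ not contained in $\Supp\Delta$, there lies a prime divisor $G\not\subset E$ of $X$ with multiplicity $1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Take $(\widetilde W,B)$ as in Lemma \ref{orb.base}, and a rational $0<t_0<1$ such that $K_{\widetilde W}+t_0B$ is big. For rational $t\in[t_0,1)$, the klt pair $(\widetilde W,tB)$ has a log canonical model $W_t$ by \cite{BCHM}. The divisors contracted by $\widetilde W\dashrightarrow W_t$ lie in the union of $\Supp B$ and the augmented base locus of $K_{\widetilde W}+t_0B$. Hence there is a sequence $t_1<t_2<\cdots$ tending to $1$ for which the contracted divisors are the same. The $W_{t_i}$ are then isomorphic in codimension one.

Put $W:=W_{t_1}$, let $B_W$ be the pushforward of $B$, and set $\Delta:=t_1B_W$ and $\lambda:=1/t_1$. Then \eqref{reduced} follows from Lemma \ref{orb.base} \eqref{mult}.

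For \eqref{ring}, take a nonzero $\sigma\in H^0(W,\lfloor m(K_W+B_W)\rfloor)$ with $m>0$. We have to show that $a_P(\sigma)\ge1-b_P$ for all $P\subset\widetilde W$. Fix a nonzero section $\sigma_0$ of some $m_0(K_W+t_1B_W)$, and write $t_i=(1-u_i)+u_it_1$. A sufficiently divisible power of $\sigma^{(1-u_i)/m}\sigma_0^{u_i/m_0}$ is a section of a multiple of $K_W+t_iB_W$. As $W_{t_i}$ is the log canonical model, it is also a section of the same multiple of $K_{\widetilde W}+t_iB$. Therefore
\[
(1-u_i)a_P(\sigma)+u_ia_P(\sigma_0)\ge1-t_ib_P.
\]
We conclude by letting $i\to\infty$, so that $u_i\to0$.
\end{proof}

\section{Hyperbolicity of smooth families}\label{main.sec}

\subsection{Statements}

\subsubsection{Notation and Assumptions}\label{Notation}

We keep the following for the rest of the paper.

\begin{itemize}
\item $(Y,D)$ is a log pair, $V=Y\setminus D$ and $K=\C(Y)$.
\item $f\colon X\to V$ is a smooth projective morphism with connected fibers of dimension $n$, and $E\subset X$ is a reduced snc divisor all of whose strata are smooth over $V$.
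\item $U=X\setminus E$. We write $F_v$ for its fiber over $v\in V$, and $F_{\Kb}$ for its geometric generic fiber.
\item $\var(f)$ is the least transcendence degree over $\C$ of an algebraically closed subfield of $\Kb$ over which the graded algebra $R(F_{\Kb})$ is defined.
\end{itemize}

If the family is defined over a countable algebraically closed field $k\subset\C$, then for very general $v$ there is a $k$-isomorphism $\Kb\simeq\C$ which identifies $F_{\Kb}$ with $F_v$ (cf.\ \cite[Lemma 2.1]{Vial}). In particular, the core of $F_{\Kb}$ specializes to the core of the very general $F_v$.

\begin{Thm}[Hyperbolicity]\label{main}
The graded algebra $R(F_{\Kb})$ is defined over the algebraic closure of $\C(C(V))$ in $\Kb$. In particular, $\var(f)\le\ess(V)$.
\end{Thm}

\begin{Rem}
The closest earlier results we know are \cite{Taj23}, which controls the whole birational type of projective fibers with good minimal models, and \cite{WW1,WW2} for pairs of log general type. Theorem \ref{main} has content also when $\bar\kappa(F_v)=-\infty$, since the core of such a fiber can have any dimension less than $n$.
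\end{Rem}

\begin{Cor}\label{three}
In the setup of \S\ref{Notation}, the following hold.
\begin{enumerate}
\item If $V$ is special, then the very general fibers $F_v$ have isomorphic core rings, and hence birational cores.
\item If $\var(f)=\dim V$, then $V$ is of log general type.
\item If $\bar\kappa(V)\ge0$, then $\var(f)\le\bar\kappa(V)$.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) We have $R(F_{\Kb})\simeq R_0\otimes_\C\Kb$ for a graded algebra $R_0$ of countable dimension. Choose the field $k$ above so that $R_0$ is defined over it. Then $R(F_v)\simeq R_0$ for very general $v$.

(2) The equality $\ess(V)=\dim V$ means that $K_Y+D$ is big.

(3) The very general fibers of the log Iitaka fibration are special by Theorem \ref{core}. So the core factors through this fibration by Lemma \ref{restriction}.
\end{proof}

\subsection{Stable quotients and their Higgs fields}

We deduce Theorem \ref{main} from a statement on all klt quotients of general type.

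\begin{Def}
A \emph{stable quotient} of $f$ is a geometrically integral projective klt pair $(W,\Delta)$ over $K$, of dimension $p\ge1$ and with rational coefficients, together with a dominant map $g\colon X_K\dashrightarrow W$. We require that $K_W+\Delta$ is ample, and that for sufficiently divisible $m$ every section of $m(K_W+\Delta)$ pulls back to a log tensor on $(X_K,E_K)$.
\end{Def}

Stable pairs with fixed numerical invariants form a proper Deligne-Mumford stack with a projective coarse moduli space \cite[Chapter 8]{Kol}, \cite{KP}. The pair $(W,\Delta)$ gives a rational map from $Y$ to this space. We denote its Stein factorization by
\[
\mu\colon Y\dashrightarrow M,\qquad K_0:=\C(M)\subset K.
\]
The stack has a finite cover by a scheme. So there are a finite extension $K_0'/K_0$, a smooth projective model $M'$ of $K_0'$, and a stable family of maximal variation
\[
\pi\colon(\W,\Delta_\W)\to M'
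\]
whose base change to $\Kb$ is $(W,\Delta)_{\Kb}$. We fix such an isomorphism. We are free to replace $M'$ by a smooth generically finite cover.

We recall that stability is preserved by base change. Also, if $Q$ is a smooth divisor on the smooth base of a stable family with normal generic fiber, then $(\W,\Delta_\W+\pi^*Q)$ is log canonical \cite[Theorem 4.54]{Kol}.

\begin{Thm}\label{moduli.map}
For every stable quotient of $f$, the fibration $\mu$ is of general type for $(Y,D)$.
\end{Thm}

\begin{Rem}
The strategy of taking a root of a pluricanonical form and iterating the Higgs field, and the comparison of connecting maps used below, are due to Viehweg and Zuo \cite{VZ1,VZ2}. Descending the resulting tensor to the orbifold base of the moduli map follows Jabbusch-Kebekus \cite{JK} and Taji \cite{Taj16,Taj23}. Iterated products of Kodaira-Spencer forms are also used in \cite{TY}. For related arguments on zeros of one-forms on uniruled varieties, see \cite{Church}.
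\end{Rem}

We use the following four results.

\begin{enumerate}
\item[(A)] (\cite[Theorem 8.1]{KP}) For a stable family of maximal variation with klt generic fiber over a normal projective base, $\pi_*\mathcal O(m(K_{\W/M'}+\Delta_\W))$ is big for sufficiently divisible $m$.
\item[(B)] (\cite{Schmid}) Consider a polarized variation of Hodge structure on the complement of an snc divisor $S\subset M'$, with unipotent local monodromies. Its graded Hodge bundle has a canonical extension $H$, with Higgs field $\theta\colon H\to H\otimes\Omega^1_{M'}(\log S)$. On a disc meeting $S$ only at $t=0$, the eigenvalues of the Hodge metric in a frame of $H$ lie between $|\log|t||^{-c}$ and $|\log|t||^{c}$, for some $c$ and small $t$.
\item[(C)] (\cite{Zuo}, see also \cite{Bru}) If moreover $\cN\subset H$ is a saturated subsheaf with $\theta(\cN)=0$, then $(\det\cN)^{-1}$ is pseudo-effective.
\item[(D)] (\cite[Theorem 7.11]{CP}) Let $M$ be smooth projective and $B$ a rational boundary with snc support. On an adapted Kawamata cover, let $\Omega^1(M,B)$ be the orbifold cotangent bundle. Over a divisor $(z_1=0)$ of coefficient $b$, it has the frame $z_1^{-b}dz_1,dz_2,\dots$. If the pullback of a big line bundle on $M$ maps nontrivially to $\Omega^1(M,B)^{\otimes\ell}$ for some $\ell>0$, then $K_M+B$ is big.
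\end{enumerate}

We start with a local estimate. Let $\X\to\Sigma$ be a smooth projective family of relative dimension $n$, defined over a neighborhood of the closure of a polydisc $\Sigma$. Let $E=\sum E_j$ be a relative snc divisor on it, and fix $N\ge1$. Take local coordinates $(x_1,\dots,x_n,y)$, where $y$ comes from the base and $E=(x_1\cdots x_l=0)$. The associated \emph{root chart} has coordinates $(w,y)$, with $x_i=w_i^N$ for $i\le l$ and $x_i=w_i$ for $i>l$.

Let $h_0$ be a K\"ahler form on $\X$ in an integral class, and let $s_j$ be the section defining $E_j$. For smooth metrics on the $\mathcal O(E_j)$ and small $\delta>0$, the form
\[
h:=h_0+\delta\sum_j\sqrt{-1}\,\partial\bar\partial|s_j|^{2/N}
\]
is smooth and K\"ahler in the root charts. We use it to measure forms in those charts.

Now consider the following data over an open subset $O\subset\Sigma$.
\begin{itemize}
\item Smooth projective families $T\to O$ and $Z\to O$ with connected fibers, of dimensions $n$ and $p$.
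\item Surjective $O$-morphisms $\psi\colon T\to\X|_O$ and $\varphi\colon T\to Z$, such that each divisor $\psi^*E_j$ is divisible by $N$.
\end{itemize}
Then $\psi$ lifts locally to the root charts. The pullbacks of the $dw_i$ and $dy_j$ generate a locally free subsheaf $\cA\subset\Omega^1_T$, independent of the choices. It fits into an exact sequence of vector bundles on $T$
\begin{equation}\label{adapted}
0\to\Omega^1_O\otimes\mathcal O_T\to\cA\to\cA^1\to0 .
\end{equation}
We put $\cA^j:=\Lambda^j\cA^1\subset\Omega^j_{T/O}$. The form $h$ gives a Hermitian metric on these bundles.

\begin{Prop}\label{estimate}
Let $v_1,\dots,v_k$ $(k\ge0)$ be holomorphic vector fields near the closure of $\Sigma$. There is a constant $c$ with the following property. For any data as above, any $\omega\in H^0(Z,\Omega^p_{Z/O})$ such that $\varphi^*\omega$ is a section of $\cA^p$, and any $y\in O$, we have
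\[
\|\theta_{v_1}\cdots\theta_{v_k}\omega\|_y^2\le c\,\deg(\psi)\,\sup_{T_y}|\varphi^*\omega|_h^2 .
\]
Here $\theta$ and $\|\cdot\|$ are the Higgs field and the Hodge norm of the primitive part of $H^p(Z_y)$, polarized by the intersection form.
\end{Prop}

\begin{proof}
Choose a $C^\infty$ lift of $v_i$ to $T_\X(-\log E)$, and let $\kappa_i$ be the restriction to the fibers of its $\bar\partial$. This is a $(0,1)$-form with values in $T_{\X/\Sigma}(-\log E)$. Since $x_i\partial_{x_i}=\frac1Nw_i\partial_{w_i}$ for $i\le l$, both the lift and $\kappa_i$ are smooth in the root charts. In particular $|\kappa_i|_h$ is bounded over $\Sigma$. The same lift splits the dual of \eqref{adapted} smoothly along $v_i$. So $\psi^*\kappa_i$ represents the extension class of \eqref{adapted} evaluated at $v_i$.

Accordingly, the exterior powers of \eqref{adapted} give connecting maps
\[
H^q(T_y,\cA^j)\to H^{q+1}(T_y,\cA^{j-1})
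\]
which are, up to sign, the contractions with $\psi^*\kappa_i$. The corresponding maps for $\Omega^1_T$ are the Higgs field of $T\to O$ \cite[\S1.4]{Katz}. The two are compatible under $\cA\subset\Omega^1_T$, and $\varphi^*$ commutes with the Higgs fields. Put $\alpha:=\theta_{v_1}\cdots\theta_{v_k}\omega$. It follows that $\pm\varphi^*\alpha\in H^{p-k,k}(T_y)$ is the Dolbeault class of the smooth form
\[
\eta:=\psi^*\kappa_1\lrcorner\cdots\lrcorner\,\psi^*\kappa_k\lrcorner\,\varphi^*\omega .
\]
It satisfies $|\eta|_h\le c_1|\varphi^*\omega|_h$, where $c_1$ is independent of the data.

Take a K\"ahler form $h_T$ near $T_y$, and put $h_\epsilon:=\psi^*h+\epsilon h_T$. The class of $h_\epsilon$ on the fibers is flat, so cup product with it commutes with $\theta$. A class of type $(p,0)$ is primitive. Hence $\varphi^*\alpha$ is primitive for $h_\epsilon$, and in the same way $\alpha$ is primitive on $Z_y$. The harmonic form has the least norm in its Dolbeault class. Thus the Hodge-Riemann relations give
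\[
\Bigl|\int_{T_y}\varphi^*(\alpha\wedge\bar\alpha)\wedge h_\epsilon^{n-p}\Bigr|
\le c_2\int_{T_y}|\eta|_{h_\epsilon}^2\,h_\epsilon^n
\le c_2\sup_{T_y}|\eta|_h^2\int_{T_y}h_\epsilon^n ,
\]
where $c_2$ depends only on $n$ and $p$. The second inequality holds because $h_\epsilon\ge\psi^*h$.

Now let $\epsilon\to0$. The forms $\psi^*h$ and $\psi^*h_0$ are cohomologous. So the last integral tends to $\deg(\psi)\int_{\X_y}h_0^n$. The left hand side tends to $\|\alpha\|^2$ times the integral of $\psi^*h_0^{n-p}$ over a general fiber of $T_y\to Z_y$. That integral is a positive integer, since $\psi$ is generically finite on $T_y$. The assertion follows.
\end{proof}

Next we check that the forms coming from $\W$ are bounded in root charts. Fix a stable quotient. Suppose that a component $G$ of $E_K$ does not dominate $W$, say it lies over $P$ with multiplicity $e$. The log discrepancy $a$ of $P$ for $(W,\Delta)$ is positive. We choose $N$ so that $ea\ge1/N$ for all such $G$.

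Let $K'/K$ be a finite Galois extension which contains $K_0'$, and over which the isomorphism with the generic fiber of $\W$ is defined. Let $Y'$ be the normalization of $Y$ in $K'$, and let $X'$ be the pullback of $X$ to the part of $Y'$ over $V$. Let $Q'\subset Y'$ be a prime divisor meeting that part, with local equation $u$. The map $Y'\dashrightarrow M'$ is defined at the generic point of $Q'$.

\begin{Lem}\label{bounded}
Let $m$ be sufficiently divisible. Let $\sigma$ be a section of $m(K_{\W/M'}+\Delta_\W)$ on the pullback of $\W$ to a neighborhood of the generic point of $Q'$. Then, over a neighborhood of a general point of $Q'$, the relative tensor $g^*\sigma$ is holomorphic in the root charts of $X'$.
\end{Lem}

\begin{proof}
It suffices to exclude poles along divisors. There is none along horizontal divisors outside $E$, by the definition of a stable quotient. There is none along the components of $E$ which dominate $W$ either. Along any other component $(x_1=0)$ of $E$, the coordinates of Lemma \ref{order} show that $g^*\sigma$ vanishes to order at least $mea\ge m/N$ as a log tensor. After the substitution $x_1=w_1^N$, this cancels the pole of $(dw_1/w_1)^m$.

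It remains to consider the fiber $G=(u=0)$ over $Q'$. Let $\beta$ be a local generator of $K_{Y'}+Q'$. Then $\sigma\beta^m$ is a log pluricanonical form on the pullback of $(\W,\Delta_\W)$, with the fiber over $Q'$ added to the boundary. This pair is log canonical, and it is proper over the base, so $G$ has a center on it. By Lemma \ref{order}, $g^*(\sigma\beta^m)$ has at most a logarithmic pole along $G$. As $X'$ is smooth over $Y'$, wedging with $\beta$ makes $\Omega^p_{X'/Y'}$ a subbundle of $\Omega^{p+\dim Y}_{X'}(\log G)$. Hence $g^*\sigma$ has no pole along $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli.map}]
We may assume that $d:=\dim M>0$. We take for $(M,B)$ the model which Lemma \ref{orb.base} attaches to $(Y,D)$ and $\mu$. We have to show that $K_M+B$ is big.

\vspace{2mm}
\noindent\emph{Step 1: a variation of Hodge structure on $M'$.}
By (A), there are an effective ample divisor $A$ on $M'$, a sufficiently divisible $m$, and a nonzero
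\[
s\in H^0(\W,m(K_{\W/M'}+\Delta_\W)-\pi^*A).
\]
Take an $m$-th root of $s$ on the geometric generic fiber of $\pi$, and resolve an irreducible component of the resulting cover. We obtain a smooth projective $p$-fold with a $p$-form $\omega$ such that $\omega^m$ is the pullback of $s$. As the generic fiber is klt, $|s|^{2/m}$ is integrable. So $\omega$ is square integrable, and hence holomorphic.

After replacing $M'$ by a generically finite cover, we can assume the following. The extension $K_0'/K_0$ is Galois, with group $\Gamma$, and it is induced by a morphism $\nu\colon M'\to M$. The above $p$-fold spreads out to a smooth projective family $Z\to M'\setminus S$ with connected fibers, where $S$ is snc. Its monodromy is trivial modulo $3$, so that the local monodromies are unipotent. The pullback of $A$, which we still call $A$, is effective and big.

Let $(H,\theta)$ be the canonical extension for the primitive part of the $p$-th cohomology of $Z$. Then $\omega$ is a nonzero rational section of $H$.

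\vspace{2mm}
\noindent\emph{Step 2: orders of the iterated Higgs field.}
Let $P\subset M$ be any prime divisor, with coefficient $b$ in $B$, and let $P'\subset M'$ be a prime divisor dominating $P$. Take coordinates at a general point of $P=(z_1=0)$. We claim that
\begin{equation}\label{claim}
\ord_{P'}(\theta_{v_1}\cdots\theta_{v_k}\omega)\ge\frac1m\ord_{P'}(A)
\end{equation}
for all $k\ge0$ and all $v_i\in\{z_1^b\partial_{z_1},\partial_{z_2},\dots,\partial_{z_d}\}$. The order is that of a section of $H$, and it may be fractional because of $z_1^b$.

Suppose first that $b=1$. Let $t$ be a local equation of $P'$, and put $a:=\ord_{P'}(A)/m$. Near the fiber over a general point of $P'$, the pair $(\W,\Delta_\W+(1-\epsilon)\pi^*P')$ is klt for $0<\epsilon<1$. By integration along the fibers, $|t|^{-2(a+1-\epsilon)}\|\omega\|^2$ is locally integrable. By (B) we get $\ord_{P'}(\omega)\ge a-\epsilon$ for all such $\epsilon$, which is \eqref{claim} for $k=0$. The $v_i$ lift to vector fields which are logarithmic along $P'$, so the $\theta_{v_i}$ preserve $H$. This proves the claim for $b=1$.

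Suppose next that $b=1-1/e<1$. By Lemma \ref{orb.base} \eqref{mult}, a prime divisor $Q\not\subset D$ of $Y$ lies over $P$ with multiplicity $e$. On a small polydisc $\Sigma\subset V$ around a general point of $Q$, we can write $\mu=(y_1^e,y_2,\dots,y_d)$. Up to constants, the $v_i$ are the images of the holomorphic vector fields $\partial_{y_1},\dots,\partial_{y_d}$.

Over $\Kb$, choose a smooth projective variety $T$ with a generically finite morphism $\psi$ onto $X_{\Kb}$ and a morphism $\varphi$ onto $Z_{\Kb}$, compatible with the rational maps to $W_{\Kb}$. By adjoining $N$-th roots of local equations, we arrange that the pullback of each component of $E$ is divisible by $N$. Enlarge $K'$ so that these are defined over it, and spread them out over a Zariski open subset of $Y'$.

Since $K_0$ is algebraically closed in $K$, the group $\Gal(K'/K)$ surjects onto $\Gamma$. The latter is transitive on the divisors dominating $P$. Hence some prime divisor $Q'\subset Y'$ over $Q$ dominates $P'$. Let $u$ be its local equation, and let $j$ be the order along $Q'$ of the pullback of $A$.

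By Lemma \ref{bounded}, $u^{-j}g^*s$ is holomorphic in the root charts. Since $(\varphi^*\omega)^m=\psi^*g^*s$, we see that $\varphi^*\omega$ is a section of $\cA^p$, and that its norm is $O(|u|^{j/m})$. Near a general point of $Q'$, and off $Q'$, the families $T$ and $Z$ are smooth and $Y'\to Y$ is \'etale. We can therefore apply Proposition \ref{estimate} to $X|_\Sigma$ and to small open subsets of this region. Its constant does not depend on the open subset, and we get
\[
\|\theta_{v_1}\cdots\theta_{v_k}\omega\|=O(|u|^{j/m}).
\]
By (B), applied on a general disc transversal to $Q'$, this proves \eqref{claim}.

\vspace{2mm}
\noindent\emph{Step 3: a big sheaf of orbifold tensors.}
Let $k\ge0$ be maximal such that $\theta^k\omega\ne0$. We regard $\theta^k\omega$ as a rational homomorphism from $T_{M'}^{\otimes k}$ to $H$. Let $\cN\subset H$ be the saturation of its image, and let $r\ge1$ be its rank. Then $\theta(\cN)=0$.

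Choose a nonzero rational section $\xi$ of $\det\cN$. The $r$-th exterior power of $\theta^k\omega$ is $\xi\otimes\tau'$, for a nonzero rational section $\tau'$ of $(\Omega^1_{M'})^{\otimes kr}$. By (C), the divisor
\[
G':=rA-m\operatorname{div}(\xi)
\]
is big. At the generic point of each $P'$ as in Step 2, $\cN$ is a subbundle of $H$. So by \eqref{claim}, the coefficients of $\tau'^{\otimes m}$ with respect to the frame $z_1^{-b}dz_1,dz_2,\dots,dz_d$ have order at least $\ord_{P'}(G')$.

Multiply the $\Gamma$-conjugates of $\tau'^{\otimes m}$ in the symmetric algebra of $(\Omega^1_M)^{\otimes krm}\otimes K_0'$, which is a domain. The product is invariant. It gives a nonzero rational section $\tau$ of $(\Omega^1_M)^{\otimes\ell}$, where $\ell=krm|\Gamma|$. Adding up the orders over the conjugates, we find that the coefficients of $\tau$ in the above frame have order at least $\ord_P(\nu_*G')$, along every prime divisor $P\subset M$.

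The divisor $\nu_*G'$ is big. In particular $\ell>0$, as otherwise $-\nu_*G'$ would be linearly equivalent to an effective divisor. On an adapted cover, $\tau$ is a nonzero map from the pullback of $\mathcal O_M(\nu_*G')$ to $\Omega^1(M,B)^{\otimes\ell}$. By (D), $K_M+B$ is big.
\end{proof}

The main theorem now follows by putting the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
If $F_{\Kb}$ is special, its core ring is a polynomial ring in one variable and there is nothing to prove. Otherwise we apply Proposition \ref{klt.model} to the core of $(X_K,E_K)$, and obtain a stable quotient $(W,\Delta)$. By Theorem \ref{moduli.map}, $\mu$ is of general type. So it factors through the core of $V$, that is, $K_0\subset\C(C(V))$. The pair $(W,\Delta)_{\Kb}$ is defined over the algebraic closure of $K_0$. By Proposition \ref{klt.model} \eqref{ring}, so is $R(F_{\Kb})$.
\end{proof}

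\appendix

\section{The core of the total space}\label{Appendix}

\subsection{Background and statement}

Popa \cite{Popa} conjectured that the log Kodaira dimension is additive for smooth projective morphisms. We refer to \cite{Park} for several cases, and to \cite{Cam23} for fibers with good minimal models. When $\bar\kappa(F_v)=-\infty$, this says only that $\bar\kappa(U)=-\infty$. The following bound is informative also in that case. As in \cite{Cam23}, we derive it from isotriviality along the fibers of the core of $V$.

\begin{Thm}[Subadditivity]\label{subadd}
In the setup of \S\ref{Notation}, let $F$ be a very general fiber. Then
\[
\ess(U)\le\ess(F)+\ess(V).
\]
\end{Thm}

\subsection{Proof of subadditivity}

We use the known fact that a connected finite \'etale Galois cover $V'$ of a special $V$ is special. Indeed, the core of $V'$ is Galois invariant by uniqueness, so it descends to a fibration $g$ of $V$. On the normalization of $Y$ in $\C(V')$, the log cotangent bundle is the pullback of $\Omega^1_Y(\log D)$ in codimension one. Hence $g$ is of general type, and so it is constant.

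\begin{proof}[Proof of Theorem \ref{subadd}]
After a proper birational modification of $V$, we can assume that its core is a morphism. Let $V_z$ be a very general fiber of it, and let $U_z\to V_z$ be the restricted family. We apply Lemma \ref{restriction} to a compactification of $U\to C(V)$ and to the core of $U$. This gives $\ess(U)\le\ess(U_z)+\ess(V)$. Hence we may assume that $V$ is special.

Put $p:=\ess(F)$. If $p>0$, let $(W,\Delta)$ be the pair which Proposition \ref{klt.model} attaches to the core of $(X_K,E_K)$. If $p=0$, let $W$ be a point. By Theorem \ref{moduli.map}, $(W,\Delta)_{\Kb}$ is the base change of a pair $(W_0,\Delta_0)$ over $\C$. This pair has a finite automorphism group. So the isomorphism is defined over a finite Galois extension $K'/K$ whose group preserves the subfield $\C(W_0)\subset\C(X')$ and acts faithfully on it.

Let $Q'\subset Y'$ be a prime divisor over a divisor of $V$, and let $G\subset X'$ be the fiber over $Q'$. We claim that $G$ dominates $W_0$. This is clear if $p=0$. If $p>0$, take a nonzero $\sigma\in H^0(W_0,m(K_{W_0}+\Delta_0))$ for sufficiently divisible $m$. By Lemma \ref{bounded}, $g^*\sigma$ is holomorphic in the root charts. If it vanished along $G$, then the integrals
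\[
\int_{X'_y}g^*|\sigma|^{2/m}\wedge h_0^{n-p}
\]
would tend to $0$ as $y$ approaches a general point of $Q'$. But by Fubini's theorem, each of them is a positive integer times $\int_{W_0}|\sigma|^{2/m}$. Thus every such $g^*\sigma$ has order $0$ along $G$. Taking ratios, $\ord_G$ is trivial on $\C(W_0)$, as claimed.

Since $f$ is smooth with connected fibers, the inertia group of $Q'$ acts trivially on $\C(G)$. By the claim, $\C(W_0)$ embeds equivariantly into $\C(G)$. Hence the inertia group is trivial. By purity of the branch locus, the normalization $V'$ of $V$ in $K'$ is \'etale over $V$, and so it is special. Passing to a finite cover does not decrease $\ess(U)$. We may thus assume that $K'=K$.

We now have a fibration $X\dashrightarrow W_0\times Y$. Its very general fibers are fibers of the cores of the $F_v$, so they are special. By Lemma \ref{restriction}, the core $c$ of $U$ factors through a map $c'\colon W_0\times Y\dashrightarrow C(U)$. Take sections $\sigma_i$ of some $L_c^{\otimes m}$ whose ratios generate $\C(C(U))$. We regard them as rational tensors on $W_0\times Y$, and examine them along a prime divisor $P$ which dominates $W_0$.
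\begin{itemize}
\item If $P=W_0\times Q$ with $Q\subset D$, they have at most logarithmic poles along $P$ by Lemma \ref{order}.
\item If $P=W_0\times Q$ with $Q\not\subset D$, then $f^{-1}(Q)$ lies over $P$ with multiplicity $1$ by the claim. So they have no pole along $P$.
\item If $P$ dominates $Y$, it gives a prime divisor of $W$ not contained in $\Supp\Delta$. By Proposition \ref{klt.model} \eqref{reduced}, they have no pole along $P$.
\end{itemize}
Therefore, for a smooth dense open subset $W_0^o\subset W_0$, the $\sigma_i$ are regular on $W_0^o\times Y$ apart from logarithmic poles along $W_0^o\times D$. We apply Lemma \ref{restriction} to the projection onto $W_0^o$. It shows that $c'$ restricts to a map of general type on $(Y,D)$, for a general slice $\{w\}\times Y$. As $V$ is special, this map is constant. Hence $c$ factors through $W_0$, and $\ess(U)\le p$.
\end{proof}

\subsection{Failure of additivity}

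Unlike in Popa's conjecture, equality need not hold in Theorem \ref{subadd}, at least for non-compact fibers.

\begin{Ex}
Let $S$ be the blow up of $\PP^2$ at the $21$ intersection points of seven general lines. Their strict transforms $P_1,\dots,P_7$ are disjoint. Put $P=\sum P_i$, and let $\Lambda$ be the pullback of a line. Then $K_S+P\sim_\Q\frac12(P+\Lambda)$ is big.

Put $V:=\prod P_i\simeq(\PP^1)^7$. Let $X$ be the blow up of $S\times V$ along the seven disjoint sections $v\mapsto(v_i,v)$, and let $E$ be the strict transform of $P\times V$. This is a family as in \S\ref{Notation}. On each fiber, $K_{X_v}+E_v$ is the pullback of $K_S+P$. So $\ess(F)=2$, and the core rings are constant, in accordance with Corollary \ref{three}.

Nevertheless $U$ is special. Indeed, the general fiber of $U\to S$ is $V$, so the core $c$ of $U$ factors through $S$. Hence the sections of $L_c^{\otimes m}$ are rational tensors on $S$. The $i$-th exceptional divisor of $X$ is not in $E$, and it lies over $P_i$ with multiplicity $1$. By Lemma \ref{order}, these tensors are regular on all of $S$. As $S$ is rational, this forces $\ess(U)=0$.
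\end{Ex}

\end{document}
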